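\documentclass[letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,enumitem}
\usepackage{algorithm,algorithmic}
\usepackage{natbib}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Ot}{\widetilde{\mathcal O}}
\newcommand{\E}{\mathbb E}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\makeatletter
\newenvironment{oracle}[1][htb]{\renewcommand{\ALG@name}{Oracle}\begin{algorithm}[#1]}{\end{algorithm}}
\makeatother

\begin{document}

\begin{center}
{\LARGE Quantum Blended Pursuit\\[2mm] for Zero-Sum Games and the Lasso}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Quantum algorithms solve zero-sum games and the Lasso with a number of queries proportional to the square root of the dimension, but the optimal dependence on the accuracy $\epsilon$ has remained open for both problems. We determine it with a \emph{quantum blended pursuit} algorithm, which alternates classical reoptimization over a small active set with quantum scans at a hierarchy of precisions. The algorithm finds an $\epsilon$-equilibrium of an $m\times n$ game with $\Ot(\sqrt{m+n}/\epsilon^2+1/\epsilon^4)$ queries, which lowers the exponent in the leading term from $5/2$ to $2$. We prove that the leading term is optimal up to logarithmic factors. The algorithm also solves the Lasso in dimension $d$ with $\Ot(\sqrt d/\epsilon^{3/2})$ queries. This improves on $\Ot(\sqrt d/\epsilon^2)$ and matches the lower bound of Chen and de Wolf, answering their question.
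\end{abstract}

\section{Introduction}

Let $A\in[-1,1]^{m\times n}$ be a payoff matrix whose entries can be queried in superposition, let $\Delta_m$ be the probability simplex in $\mathbb R^m$, and let $\epsilon\in(0,1)$. Our first problem is to compute an $\epsilon$-equilibrium:
\begin{align}
\text{Find }(x,y)\in\Delta_m\times\Delta_n\text{ such that }\max_i\,(Ay)_i-\min_j\,(A^\top x)_j\leq\epsilon.\label{game}
\end{align}
Our second problem is the Lasso. Given the same access to data $X\in[-1,1]^{N\times d}$ and labels $b\in[-1,1]^N$, and writing $\mathcal B$ for the unit $\ell_1$-ball of $\mathbb R^d$:
\begin{align}
\text{Find }\theta\in\mathcal B\text{ such that }F(\theta)\leq\min_{\mathcal B}F+\epsilon,\qquad F(\theta)\coloneqq\frac1{2N}\|X\theta-b\|_2^2.\label{lasso}
\end{align}
Both problems have sparse approximate solutions, and the difficulty is to locate their support without reading the input.

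Classically, Problem~\eqref{game} can be solved with $\Ot((m+n)/\epsilon^2)$ queries \citep{gk95}. \citet{lcw19} gave a quantum algorithm with $\Ot(\sqrt{m+n}/\epsilon^4)$ queries and a lower bound of $\Omega(\sqrt{m+n})$. \citet{vag19} obtained $\Ot(\sqrt{m+n}/\epsilon^3)$ and derived a quantum solver for linear programs from it. To our knowledge, the best bounds to date are $\Ot(\sqrt{m+n}/\epsilon^{5/2}+1/\epsilon^3)$ \citep{bouland23} and $\Ot(\sqrt{m+n}/\epsilon^{5/2})$ \citep{gao23}. All these algorithms are quantum implementations of multiplicative weights. A separate line of work counts matrix-vector products \citep{ks24,kos26}, each of which reads all of $A$.

For Problem~\eqref{lasso}, \citet{cdw23} ran the Frank-Wolfe algorithm with quantum minimum finding. This takes $\mathcal O(1/\epsilon)$ scans of the coordinates at $\Ot(\sqrt d/\epsilon)$ queries each. They proved a lower bound of $\Omega(\sqrt d/\epsilon^{3/2})$ and asked which of the two exponents is correct.

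Our starting point is the Blended Matching Pursuit algorithm of \citet{cp19}, which builds on \citet{bpz17,bptw19}. It makes as much progress as it can with the atoms it already holds. When it turns to the dictionary, it asks a weak-separation oracle for any atom that passes a threshold, and it rescales that threshold geometrically so that full scans are rare. This is well suited to the quantum setting, where only the scans have a cost that grows polynomially with the dimension. However, a quantum scan becomes more expensive as its threshold decreases, and new atoms may be needed many times at the final accuracy. We therefore keep all thresholds in use simultaneously and arrange for almost all scans to be coarse.

\paragraph{Contributions.} We introduce a \emph{Quantum Blended Pursuit} algorithm (QBP) for feasibility problems with many convex constraints. It performs only polylogarithmically many scans at the finest precision, and these dominate its cost. We obtain the following results.
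\begin{enumerate}[label=(\roman*)]
\item Problem~\eqref{game} can be solved with $\Ot(\sqrt{m+n}/\epsilon^2+1/\epsilon^4)$ queries.
\item Problem~\eqref{game} requires $\widetilde\Omega(\sqrt{m+n}/\epsilon^2)$ queries once $m$ and $n$ exceed $1/\epsilon^2$ by a polylogarithmic factor.
\item Problem~\eqref{lasso} can be solved with $\Ot(\sqrt d/\epsilon^{3/2})$ queries, for all $d$ and $\epsilon$.
\end{enumerate}

Several ingredients are borrowed. Sampling violated constraints into a working set is due to \citet{clarkson95}, and solving a game on its active strategies is the double oracle method of \citet{mgb03}. We use margin bounds as in \citet{sfbl98}, and our recursion is reminiscent of the boosting procedure of \citet{schapire90}. Batched quantum sampling appears in \citet{hamoudi22} and \citet{gao23}. The outer loop for the Lasso is an iterative Hessian sketch \citep{pw16}. The new element is the schedule of precisions and its analysis.

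\paragraph{Outline.} Section~\ref{sec:pre} describes the model and builds the separation oracle. Section~\ref{sec:qbp} presents QBP, whose complexity is analyzed in Section~\ref{sec:an}. Section~\ref{sec:lb} contains the lower bound for games. Auxiliary results are collected in the Appendix.

\section{Preliminaries}
\label{sec:pre}

We write $[D]\coloneqq\{1,\ldots,D\}$. The notations $\Ot$ and $\widetilde\Omega$ hide fixed powers of the logarithms of $m$, $n$, $d$, $D$, and of the inverse accuracy and failure probability. A query to $A$ is the unitary $|i,j,w\rangle\mapsto|i,j,w\oplus A_{ij}\rangle$, and likewise for $X$ and $b$. All outputs are classical vectors, given by their nonzero entries.

\subsection{Quantum subroutines}

We use amplitude estimation and amplitude amplification \citep[Theorems~12 and~3]{bhmt02} in the following standard forms.

\begin{fact}
\label{fact:est}
Suppose that a random variable with values in $[-R,R]$ can be sampled with $\mathcal O(1)$ queries. Then a quantum circuit with $\mathcal O((1+R/\sigma)\ln(2/\eta))$ queries estimates its mean within $\sigma$ with probability at least $1-\eta$. The random variable may depend on an index held in superposition.
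\end{fact}

\begin{fact}
\label{fact:amp}
Let $U$ be a quantum circuit that outputs an index and accepts with probability $a$, and let $a_0\in(0,1]$. There is a procedure with $\mathcal O(1/\sqrt{a_0})$ uses of $U$ and $U^{-1}$ that either fails or returns an index distributed as the output of $U$ conditioned on acceptance. If $a\geq a_0$, it fails with probability at most $1/2$.
\end{fact}

The distribution in Fact~\ref{fact:amp} is exact because amplitude amplification only rescales the accepting component of the state.

\subsection{Feasibility problems and their width}

Let $\mathcal K$ be a compact convex set in a Euclidean space and let $f_1,\ldots,f_D:\mathcal K\to\mathbb R$ be continuous and convex. We will reduce both of our problems to the following one:
\begin{align}
\text{Find }z\in\mathcal K\text{ such that }f_j(z)\leq\epsilon\text{ for all }j\in[D].\label{feas}
\end{align}
Let $h\coloneqq\lfloor\log_2D\rfloor+1$. We make three assumptions, with a parameter $\rho>\epsilon$.
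\begin{enumerate}[label=(A\arabic*)]
\item\label{a1} \emph{Width.} We have $f_j\leq\rho$ on $\mathcal K$ for all $j$. Moreover, for all $P\geq1$ and $j_1,\ldots,j_P\in[D]$,
\begin{align}
\E\sup_{z\in\mathcal K}\frac1P\sum_{s=1}^P\zeta_sf_{j_s}(z)\leq\frac\rho{\sqrt P},\label{rad}
\end{align}
where $\zeta_1,\ldots,\zeta_P$ are independent uniform signs.
\item\label{a2} \emph{Estimation.} For every known $z\in\mathcal K$, $\sigma\in(0,\rho]$, and $\eta>0$, there is a quantum circuit with $\Ot(1/\sigma)$ queries that, on input $j$, estimates $f_j(z)$ within $\sigma$ with probability at least $1-\eta$.
\item\label{a3} \emph{Restricted solver.} Given $\mathcal S\subseteq[D]$, a procedure $\mathrm{Solve}(\mathcal S)$ returns $z\in\mathcal K$ with $f_j(z)\leq\epsilon/(4h)$ for all $j\in\mathcal S$.
\end{enumerate}
The queries made by $\mathrm{Solve}$ are counted separately. Condition~\eqref{rad} enters through the following bound \citep[Theorem~3.3 and Lemma~5.7]{mrt18}.

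\begin{fact}
\label{fact:dev}
Assume \eqref{rad}. Let $\psi:\mathbb R\to[0,1]$ be $\lambda$-Lipschitz, and let $j_1,\ldots,j_P$ be independent samples from a distribution $\mu$ on $[D]$. With probability at least $1-\eta$, every $z\in\mathcal K$ satisfies
\begin{align*}
\E_{j\sim\mu}\,\psi(f_j(z))\leq\frac1P\sum_{s=1}^P\psi(f_{j_s}(z))+\frac{2\lambda\rho+\sqrt{\ln(1/\eta)}}{\sqrt P}.
\end{align*}
\end{fact}

\subsection{Sampled weak-separation oracle}

A \emph{test} is a quantum circuit that accepts each input $j\in[D]$ with some probability $p_j$. Oracle~\ref{qsep} returns a small set of constraints that represents the accepted ones. We allow arbitrary values of $p_j$, since a test built from estimates has no definite answer near its threshold.

\begin{oracle}[h]
\caption{Sampled weak separation $\mathrm{QSep}(\mathrm{Test},\sigma,\delta,\eta)$}
\label{qsep}
\textbf{Input:} A test, margin $\sigma\in(0,\rho]$, fraction $\delta\in(0,1)$, failure probability $\eta\in(0,1)$.\\
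\textbf{Output:} A set $\mathcal R\subseteq[D]$.
\begin{algorithmic}[1]
\STATE $L\leftarrow\lceil\ln(2D/\eta)\rceil$
\STATE $P\leftarrow$ the least power of two with $P\geq4\delta^{-2}(4\rho/\sigma+\sqrt L)^2$
\STATE \textbf{if} $P\geq D$ \textbf{then return} $[D]$
\STATE $U\leftarrow$ the circuit that draws $j\in[D]$ uniformly and applies $\mathrm{Test}$ to it
\FOR{$r=1,2,4,\ldots,P$}
\STATE Run the procedure of Fact~\ref{fact:amp} on $U$ with $a_0=r/(2D)$, $4rL$ times
\ENDFOR
\STATE \textbf{return} the set of all indices obtained
\end{algorithmic}
\end{oracle}

\begin{lemma}
\label{lem:sep}
Assume \ref{a1}. Oracle~\ref{qsep} uses the test $\mathcal O(L\sqrt{DP})$ times and returns at most $8LP$ indices. With probability at least $1-\eta$, every $z\in\mathcal K$ with $f_j(z)\leq\sigma/2$ for all $j\in\mathcal R$ satisfies
\begin{align}
\big|\{j\in[D]\mid p_j\geq1/2,\ f_j(z)>\sigma\}\big|\leq\delta M,\qquad\text{where }M\coloneqq\sum_{j=1}^Dp_j.\label{net}
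\end{align}
\end{lemma}

\begin{proof}
The case $P\geq D$ is trivial, so let $P<D$. There are $\sum_r4rL\leq8LP$ runs, and they use the test $\sum_r4rL\cdot\mathcal O(\sqrt{D/r})=\mathcal O(L\sqrt{DP})$ times. The circuit $U$ accepts with probability $M/D$, and a successful run returns $j$ with probability $\mu_j\coloneqq p_j/M$.

If $M<1/2$, then the set in \eqref{net} is empty.

If $1/2\leq M\leq P$, then some $r$ in the loop satisfies $r/2\leq M\leq r$. Each run for this $r$ returns a given $j$ with $p_j\geq1/2$ with probability at least $\mu_j/2\geq1/(4r)$. Thus $j$ is missed with probability at most $e^{-L}\leq\eta/D$. With probability at least $1-\eta$, all such $j$ belong to $\mathcal R$, and the set in \eqref{net} is again empty.

If $M>P$, consider the $4PL$ runs with $r=P$. Each succeeds with probability at least $1/2$. By Hoeffding's inequality, fewer than $P$ succeed with probability at most $e^{-PL/2}\leq\eta/2$. Conditionally on which runs succeed, the first $P$ indices are independent samples from $\mu$. Apply Fact~\ref{fact:dev}, with failure probability $\eta/2$, to the function $\psi$ that equals $0$ up to $\sigma/2$, equals $1$ from $\sigma$ on, and is affine in between. For $z$ as in the statement, the empirical term vanishes, so
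\begin{align*}
\mu(\{j\mid f_j(z)>\sigma\})\leq\frac{4\rho/\sigma+\sqrt L}{\sqrt P}\leq\frac\delta2.
\end{align*}
Every $j$ with $p_j\geq1/2$ has $\mu_j\geq1/(2M)$, and \eqref{net} follows.
\end{proof}

\section{The Quantum Blended Pursuit algorithm}
\label{sec:qbp}

QBP is the recursive procedure of Algorithm~\ref{qbp}. The active set $\mathcal S$ is shared by all calls and never shrinks. To solve Problem~\eqref{feas}, we set $\mathcal S\leftarrow\varnothing$ and call $\mathrm{QBP}(\epsilon)$.

\begin{algorithm}[h]
\caption{Quantum Blended Pursuit $\mathrm{QBP}(\phi)$}
\label{qbp}
\textbf{Input:} Threshold $\phi\geq\epsilon$. The parameters are $\tau\coloneqq4h^2$, $T\coloneqq2h\tau$, and $\eta'\in(0,1)$.\\
\textbf{Output:} A point of $\mathcal K$.
\begin{algorithmic}[1]
\STATE \textbf{if} $\phi\geq\rho$ \textbf{then return} $\mathrm{Solve}(\mathcal S)$\hfill\COMMENT{constrained step}\label{l:solve}
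\STATE $\sigma\leftarrow\phi/(2h)$
\FOR{$t=1$ \textbf{to} $T$}
\FOR{$c=0$ \textbf{to} $h-1$}
\STATE Define $\mathrm{Test}_{t,c}(j)$: estimate each of $f_j(z_1),\ldots,f_j(z_{t-1})$ within $\sigma/2$ with failure probability $1/(2DT)$, and accept if at least $c$ estimates exceed $(c+1/2)\sigma$\label{l:test}
\STATE $\mathcal S\leftarrow\mathcal S\cup\mathrm{QSep}(\mathrm{Test}_{t,c},\sigma,1/(4T),\eta')$\hfill\COMMENT{full step}\label{l:full}
\ENDFOR
\STATE $z_t\leftarrow\mathrm{QBP}(\tau\phi)$\label{l:rec}
\ENDFOR
\STATE \textbf{return} $(z_1+\cdots+z_T)/T$\hfill\COMMENT{dual step}\label{l:avg}
\end{algorithmic}
\end{algorithm}

\begin{remark}[Running time]
Our theorems count queries. In both applications, $\mathrm{Solve}$ is a linear or convex quadratic program of size $\mathrm{poly}(\ln(D)/\epsilon)$, and the tests only sample from stored vectors of that size. With quantum-readable classical memory, as assumed in the earlier algorithms, the running time is therefore the query bound times a polylogarithmic factor, plus an additive $\mathrm{poly}(\ln(D)/\epsilon)$.
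\end{remark}

\paragraph{Blending.} Constrained steps (Line~\ref{l:solve}) produce all the iterates and never look beyond the active set. Full steps (Line~\ref{l:full}) enlarge the active set and do not move the iterate. Every point returned by a call is an average of outputs of $\mathrm{Solve}$. Hence a constraint, once active, is satisfied to the final accuracy by all later calls, however coarse their thresholds are.

\paragraph{Thresholds.} A call with threshold $\phi$ has to return a point that violates no constraint by more than $\phi$. Its recursive calls provide points with violations at most $\tau\phi$. The full steps ensure that each constraint is violated by more than $\phi/2$ at fewer than $h$ of these points. Averaging (Line~\ref{l:avg}) then divides the bound on the violation by $\tau$, which is the role of the dual step in Blended Matching Pursuit.

\paragraph{Parameters.} A scan at threshold $\phi$ collects about $\rho^2/\phi^2$ constraints. It uses about $\sqrt D\rho/\phi$ tests, each costing about $1/\phi$ queries. Moving down one level of the recursion thus makes a scan cheaper by a factor $\tau^2$, and it multiplies the number of scans by $T$. We choose $\tau$ so that $T=\tau^{3/2}$. The costs of the levels then decrease geometrically.

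\subsection{Complexity analyses}
\label{sec:an}

We first analyze the general problem (Theorem~\ref{th:gen}). The bound for games (Theorem~\ref{th:game}) follows directly. The bound for the Lasso (Theorem~\ref{th:lasso}) needs an outer loop that makes the width small.

\begin{theorem}[General case]
\label{th:gen}
Assume \ref{a1}--\ref{a3}, and let $\eta\in(0,1)$ and $\eta'\coloneqq\eta/(2h(\tau\rho/\epsilon)^{3/2})$. With probability at least $1-\eta$, the call $\mathrm{QBP}(\epsilon)$ solves Problem~\eqref{feas}. It calls $\mathrm{Solve}$ at most $(\tau\rho/\epsilon)^{3/2}$ times. Up to factors polylogarithmic in $D$, $\rho/\epsilon$, $1/\epsilon$, and $1/\eta$, it makes at most $\sqrt D\rho/\epsilon^2$ other queries and its active set has size at most $\rho^2/\epsilon^2$.
\end{theorem}

\begin{proof}
Let $\phi_i\coloneqq\tau^i\epsilon$ and let $I$ be the least index with $\phi_I\geq\rho$. For $i\leq I$, there are $T^i=\tau^{3i/2}$ calls with threshold $\phi_i$. Thus $\mathrm{Solve}$ is called $T^I\leq(\tau\rho/\epsilon)^{3/2}$ times, and $\mathrm{QSep}$ is called $\sum_{i<I}hT^{i+1}\leq2hT^I$ times. By a union bound, the conclusion of Lemma~\ref{lem:sep} holds in all calls to $\mathrm{QSep}$ with probability at least $1-\eta$. We work on this event.

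We show by downward induction on $i$ that each call with threshold $\phi=\phi_i$ returns $z\in\mathcal K$ such that
\begin{enumerate}[label=(\alph*)]
\item $f_j(z)\leq\epsilon/(4h)$ for every $j$ that is active when the call starts;
\item $f_j(z)\leq\phi$ for every $j\in[D]$.
\end{enumerate}
For $i=I$, these are \ref{a3} and \ref{a1}. Let $i<I$. Property (a) follows from the induction hypothesis and convexity, because $\mathcal S$ only grows. To prove (b), define for $c\in\{0,\ldots,h\}$
\begin{align*}
Z_c\coloneqq\{j\in[D]\mid f_j(z_t)>c\sigma\text{ for at least }c\text{ values of }t\in[T]\}.
\end{align*}
In particular $Z_0=[D]$.

Fix $c<h$ and $t\in[T]$, and let $p_j$ be the acceptance probability of $\mathrm{Test}_{t,c}(j)$. All estimates in Line~\ref{l:test} are accurate with probability at least $1-1/(2D)$. This has two consequences.
\begin{itemize}
\item If $j\notin Z_c$, then $p_j\leq1/(2D)$. Hence $\sum_jp_j\leq|Z_c|+1/2$.
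\item If $f_j(z_s)>(c+1)\sigma$ for at least $c$ values of $s<t$, then $p_j\geq1/2$.
\end{itemize}
Let $Y_t$ be the set of those $j$ for which $t$ is the $(c+1)$-th time at which $f_j(z_t)>(c+1)\sigma$. Every $j\in Y_t$ has $p_j\geq1/2$ and $f_j(z_t)>\sigma$. The output of $\mathrm{QSep}$ for $(t,c)$ is active when the call computing $z_t$ starts. By (a), $z_t$ satisfies these constraints within $\epsilon/(4h)\leq\sigma/2$. Since \eqref{net} holds simultaneously for all such points, it applies to $z_t$ and gives $|Y_t|\leq(|Z_c|+1/2)/(4T)$. The sets $Y_t$ cover $Z_{c+1}$, so
\begin{align*}
|Z_{c+1}|\leq\frac{|Z_c|+1/2}4.
\end{align*}
As both cardinalities are integers, this implies $|Z_{c+1}|\leq|Z_c|/2$. Therefore $|Z_h|\leq D/2^h<1$, and $Z_h$ is empty.

Thus each $j$ has $f_j(z_t)>h\sigma=\phi/2$ for fewer than $h$ values of $t$. For those values, $f_j(z_t)\leq\tau\phi$ by the induction hypothesis. By convexity,
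\begin{align*}
f_j\Big(\frac1T\sum_{t=1}^Tz_t\Big)\leq\frac\phi2+\frac{h\tau\phi}T=\phi.
\end{align*}
This proves (b), and the case $i=0$ shows that the output solves Problem~\eqref{feas}.

It remains to bound the cost. Here $\Ot$ hides the factors listed in the statement, which include $h$, $\tau$, and $T$. In a call with threshold $\phi_i<\rho$, Oracle~\ref{qsep} has $P=\Ot(\rho^2/\phi_i^2)$, and each test costs $\Ot(1/\phi_i)$ queries by \ref{a2}. By Lemma~\ref{lem:sep}, the $hT$ full steps of this call make $\Ot(\sqrt D\rho/\phi_i^2)$ queries and add $\Ot(\rho^2/\phi_i^2)$ indices. Both bounds now follow from
\begin{align*}
\sum_{i<I}\frac{T^i}{\phi_i^2}=\frac1{\epsilon^2}\sum_{i<I}\tau^{-i/2}\leq\frac2{\epsilon^2}.
\end{align*}
\end{proof}

For games, the constraints are the pure strategies of the two players, and the restricted solver computes an equilibrium of the active subgame.

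\begin{theorem}[Zero-sum games]
\label{th:game}
There is a quantum algorithm that solves Problem~\eqref{game} with probability at least $1-\eta$ using
\begin{align*}
\Ot\left(\frac{\sqrt{m+n}}{\epsilon^2}+\frac1{\epsilon^4}\right)
\end{align*}
queries. The strategies it returns have $\Ot(1/\epsilon^2)$ nonzero entries.
\end{theorem}

\begin{proof}
Let $\mathcal K\coloneqq\Delta_m\times\Delta_n\times[-1,1]$ and $D\coloneqq m+n$. For $z=(x,y,v)$, assign the constraint function $(Ay)_i-v$ to row $i$ and $v-(A^\top x)_j$ to column $j$. If all of them are at most $\epsilon/2$, then $(x,y)$ solves Problem~\eqref{game}.

Each constraint function has the form $\langle a,z\rangle$ with $a\in[-1,1]^{D+1}$, and $\|z\|_1\leq3$ on $\mathcal K$. By Fact~\ref{fact:massart}, Assumption~\ref{a1} holds with $\rho\coloneqq3\sqrt{2\ln(2D+2)}$.

Draw a coordinate $l$ with probability $|z_l|/3$ and output $3\operatorname{sign}(z_l)a_l$, or output $0$ with the remaining probability. This is a bounded unbiased estimator of $\langle a,z\rangle$ that uses at most one query. By Fact~\ref{fact:est}, Assumption~\ref{a2} holds.

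For \ref{a3}, take the rows and columns in $\mathcal S$, together with the first row and the first column. Read the corresponding submatrix, and return an exact equilibrium $(x,y)$ of this subgame with its value $v$. Then all active constraint functions are nonpositive.

Apply Theorem~\ref{th:gen} with accuracy $\epsilon/2$. The scans make $\Ot(\sqrt D/\epsilon^2)$ queries, and $|\mathcal S|=\Ot(1/\epsilon^2)$. We store the entries that have been read, so all calls to $\mathrm{Solve}$ together make at most $(|\mathcal S|+1)^2$ queries.
\end{proof}

For the Lasso, we also maintain an upper estimate $\Phi$ of the primal gap and shrink it geometrically. The iterates of a phase then stay in a region of width $\mathcal O(\sqrt\Phi)$. To keep the constrained steps cheap, we sketch the quadratic part of $F$ and estimate only its linear part to high precision.

\begin{theorem}[Lasso]
\label{th:lasso}
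For all $N$, $d$, and $\epsilon$, there is a quantum algorithm that solves Problem~\eqref{lasso} with probability at least $1-\eta$ using
\begin{align*}
\Ot\left(\frac{\sqrt d}{\epsilon^{3/2}}\right)
\end{align*}
queries. The vector it returns has $\Ot(1/\epsilon)$ nonzero entries.
\end{theorem}

\begin{proof}
Let $F^*\coloneqq\min_{\mathcal B}F$, $\kappa\coloneqq48$, and $s\coloneqq\kappa^{-2}$. A \emph{phase} starts from $\Phi\in(0,1]$ and $\theta_0\in\mathcal B$ with $F(\theta_0)-F^*\leq\Phi$. We show how it produces $\theta_1\in\mathcal B$ with $F(\theta_1)-F^*\leq(1-s/2)\Phi$. The first phase has $\theta_0=0$ and $\Phi=1$, so $\mathcal O(\ln(2/\epsilon))$ phases suffice. The failure probability is divided equally among them.

Let $\xi\coloneqq s\Phi/6$ and $g\coloneqq\nabla F(\theta_0)$. With $Q(w)\coloneqq\|Xw\|_2^2/(2N)$, we have
\begin{align*}
F(\theta_0+w)=F(\theta_0)+\langle g,w\rangle+Q(w).
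\end{align*}
Draw $k=\Ot(1/\xi)$ row indices as in Lemma~\ref{lem:sketch}, without reading these rows. Let $\widehat X$ be the matrix of these rows divided by $\sqrt k$, and let $\widehat Q(w)\coloneqq\|\widehat Xw\|_2^2/2$. Note that $\|\widehat X\theta\|_2\leq1$ for $\theta\in\mathcal B$. By Lemma~\ref{lem:sketch}, we may assume that
\begin{align}
Q(w)\leq\kappa\widehat Q(w)+\xi\quad\text{and}\quad\widehat Q(w)\leq\kappa Q(w)+\xi\qquad\text{whenever }\|w\|_1\leq2.\label{sk}
\end{align}
Define the model $M(\theta)\coloneqq\langle g,\theta-\theta_0\rangle+\kappa\widehat Q(\theta-\theta_0)$. By \eqref{sk}, every $\theta\in\mathcal B$ satisfies
\begin{align}
M(\theta)\geq F(\theta)-F(\theta_0)-\xi\geq-2\Phi.\label{low}
\end{align}
We apply Theorem~\ref{th:gen} with accuracy $\xi$ to the set $\mathcal K\coloneqq\{\theta\in\mathcal B\mid M(\theta)\leq\Phi\}$ and the $D=2d$ functions
\begin{align*}
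f_v(\theta)\coloneqq\langle\nabla M(\theta),\theta-v\rangle,\qquad v\in\{\pm e_1,\ldots,\pm e_d\}.
\end{align*}
These functions are convex, since their Hessian is $2\kappa\widehat X^\top\widehat X$.

\emph{Width.} Let $\theta\in\mathcal K$ and $w\coloneqq\theta-\theta_0$. By \eqref{low},
\begin{align*}
-2\Phi\leq M(\theta_0+w/2)=\frac{M(\theta)}2-\frac{\kappa\widehat Q(w)}4.
\end{align*}
Hence $\kappa\widehat Q(w)\leq10\Phi$, and $|\langle g,w\rangle|=|M(\theta)-\kappa\widehat Q(w)|\leq12\Phi$. In particular $\|\widehat Xw\|_2=\mathcal O(\sqrt\Phi)$. Now decompose
\begin{align}
f_v(\theta)=\langle g,\theta_0-v\rangle+\Big(\langle g,w\rangle+\kappa\langle\widehat Xw,\widehat X\theta\rangle\Big)-\kappa\langle\widehat Xw,\widehat Xv\rangle.\label{dec}
\end{align}
The second and third terms are $\mathcal O(\sqrt\Phi)$ in absolute value. For the first term, $Q(v-\theta_0)\leq2$ gives
\begin{align*}
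-\Phi\leq F\big(\theta_0+\sqrt\Phi(v-\theta_0)\big)-F(\theta_0)\leq-\sqrt\Phi\,\langle g,\theta_0-v\rangle+2\Phi,
\end{align*}
so $\langle g,\theta_0-v\rangle\leq3\sqrt\Phi$. Thus $f_v\leq\mathcal O(\sqrt\Phi)$ on $\mathcal K$.

We bound the left-hand side of \eqref{rad} term by term. The first term of \eqref{dec} does not depend on $\theta$ and contributes $0$. The second does not depend on $v$ and contributes at most $\mathcal O(\sqrt\Phi)\,\E|\sum_l\zeta_l|/P$. The third contributes at most $\mathcal O(\sqrt\Phi)\,\E\|\sum_l\zeta_l\widehat Xv_l\|_2/P$. Both expectations are at most $\sqrt P$. Therefore \ref{a1} holds with $\rho=\Theta(\sqrt\Phi)$.

\emph{Estimation.} Let $X_i$ denote the $i$-th row of $X$. For a uniform row $i$ and a uniform sampled row $i'$,
\begin{align*}
f_v(\theta)=\E\big[(\langle X_i,\theta_0\rangle-b_i)\langle X_i,\theta-v\rangle\big]+\kappa\,\E\big[\langle X_{i'},\theta-\theta_0\rangle\langle X_{i'},\theta-v\rangle\big].
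\end{align*}
Replace each inner product by an independent one-query estimator, as in the proof of Theorem~\ref{th:game}. This gives a bounded unbiased estimator with $\mathcal O(1)$ queries, so \ref{a2} follows from Fact~\ref{fact:est}. In the same way, a coordinate $g_j$ can be estimated within $\xi/(8h)$ with $\Ot(1/\xi)$ queries. We estimate each $g_j$ at most once per phase, with failure probability small enough for a union bound over all $d$ coordinates.

\emph{Restricted solver.} Let $J$ be the set of coordinates that occur in $\mathcal S$ or in the support of $\theta_0$. For each $j\in J$ not yet treated in this phase, read column $j$ of $\widehat X$ and estimate $g_j$. Let $\widetilde M$ be the model with these estimates in place of $g$. Return a minimizer $\theta$ of $\widetilde M$ over the points of $\mathcal B$ supported on $J$.

For $v\in\mathcal S$, optimality gives $\langle\nabla\widetilde M(\theta),\theta-v\rangle\leq0$. Since $\|\theta-v\|_1\leq2$, we obtain $f_v(\theta)\leq\xi/(4h)$. Similarly, $M(\theta)\leq\widetilde M(\theta)+\xi/(4h)\leq\widetilde M(\theta_0)+\xi/(4h)\leq\Phi$, so $\theta\in\mathcal K$. This is \ref{a3}.

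\emph{Progress.} Theorem~\ref{th:gen} yields $\theta_1\in\mathcal K$ with $f_v(\theta_1)\leq\xi$ for all $v$. By convexity, $M(\theta_1)\leq\min_{\mathcal B}M+\xi$. Let $\theta^*$ minimize $F$ over $\mathcal B$ and let $w^*\coloneqq\theta^*-\theta_0$. By \eqref{sk} and $s\kappa^2=1$,
\begin{align*}
\min_{\mathcal B}M\leq M(\theta_0+sw^*)\leq s\langle g,w^*\rangle+s^2\kappa\big(\kappa Q(w^*)+\xi\big)\leq s\big(F^*-F(\theta_0)\big)+\xi.
\end{align*}
Together with \eqref{low}, this gives
\begin{align*}
F(\theta_1)-F^*\leq(1-s)\big(F(\theta_0)-F^*\big)+3\xi\leq(1-s/2)\Phi.
\end{align*}

\emph{Cost.} The scans of a phase make $\Ot(\sqrt d\rho/\xi^2)=\Ot(\sqrt d/\Phi^{3/2})$ queries, and $|\mathcal S|=\Ot(\rho^2/\xi^2)=\Ot(1/\Phi)$. The support of $\theta_1$ lies in the final set $J$. Summing over the earlier phases, $|J|=\Ot(1/\Phi)$. Since also $|J|\leq d$, we have $|J|=\Ot(\sqrt{d/\Phi})$. Each coordinate in $J$ costs $k+\Ot(1/\xi)=\Ot(1/\Phi)$ queries, so the restricted solver also makes $\Ot(\sqrt d/\Phi^{3/2})$ queries. All phases have $\Phi>\epsilon$, and the theorem follows.
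\end{proof}

\begin{remark}[Optimality of the bounds]
Table~\ref{table} compares the upper and lower bounds. The lower bound of \citet{cdw23} holds for small $\epsilon$ and $d$ at least of order $1/\epsilon$. It is stated for the population loss, which reduces to Problem~\eqref{lasso} with $N=\mathcal O(\ln(d)/\epsilon^2)$ samples. Theorem~\ref{th:lasso} matches it in this whole range. Theorem~\ref{th:game} matches Theorem~\ref{th:lb} whenever the latter applies and $m+n\geq1/\epsilon^4$.
\end{remark}

\begin{table}[h]
\caption{Quantum query complexity, up to logarithmic factors.}
\label{table}
\centering
\begin{tabular}{llll}
\toprule
\textbf{Problem}&\textbf{Previous upper bound}&\textbf{QBP}&\textbf{Lower bound}\\
\midrule
Games&$\sqrt{m+n}/\epsilon^{5/2}$&$\sqrt{m+n}/\epsilon^2+1/\epsilon^4$&$\sqrt{m+n}/\epsilon^2$ (Theorem~\ref{th:lb})\\
Lasso&$\sqrt d/\epsilon^2$&$\sqrt d/\epsilon^{3/2}$&$\sqrt d/\epsilon^{3/2}$ \citep{cdw23}\\
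\bottomrule
\end{tabular}
\end{table}

\section{A lower bound for zero-sum games}
\label{sec:lb}

We hide about $1/\epsilon^2$ slightly biased rows among unbiased ones and show that every good strategy reveals many of them. \citet{cdw23} hide biased columns in a similar way for the Lasso. The fact that random games force supports of order $1/\epsilon^2$ is classical; see, e.g., \citet{ky15}.

\subsection{Finding hidden biased strings}

Let $\ell$ and $\beta$ be even positive integers. A string in $\{\pm1\}^\ell$ is \emph{marked} if it has $\ell/2+1$ entries equal to $+1$, and \emph{unmarked} if it has $\ell/2$ such entries.

\begin{lemma}
\label{lem:hidden}
Suppose that the input consists of $k$ blocks of $\beta$ strings, and that each block contains one marked string and $\beta-1$ unmarked strings. Finding all marked strings with probability at least $2/3$ requires $\Omega(k\ell\sqrt\beta)$ quantum queries.
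\end{lemma}

\begin{proof}
It suffices to prove the bound for computing the parity of the number of blocks whose marked string lies in their first half. We relate two inputs if one is obtained from the other as follows. Choose a block, flip a $+1$ in its marked string, and flip a $-1$ in a string from the other half of that block. This relation is symmetric and changes the parity. Each input has $kq$ neighbors, where $q\coloneqq(\ell/2+1)(\beta/2)(\ell/2)$.

A given position of a marked string is changed in at most $(\beta/2)(\ell/2)$ neighbors. A given position of an unmarked string is changed in at most $\ell/2+1$ neighbors. If two related inputs differ at a position, then its string is marked in one input and unmarked in the other. Fact~\ref{fact:adv} therefore gives the lower bound $\Omega(kq/\sqrt q)=\Omega(k\ell\sqrt\beta)$.
\end{proof}

\subsection{Reduction to equilibrium computation}

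\begin{theorem}[Lower bound]
\label{th:lb}
There is a constant $C$ with the following property. Let $\epsilon\in(0,1/16]$ and $\Lambda\coloneqq\ln(m+n)$, and suppose that $\min\{m,n\}\geq C\Lambda^5/\epsilon^2$. Every quantum algorithm that solves Problem~\eqref{game} with probability at least $2/3$ for all $A\in\{\pm1\}^{m\times n}$ makes $\Omega(\sqrt{m+n}/(\epsilon^2\Lambda^2))$ queries.
\end{theorem}

\begin{proof}
Replacing $A$ by $-A^\top$ if necessary, we assume that $m\geq n$. Let the algorithm make $q$ queries, and set
\begin{align*}
\ell\coloneqq2\left\lfloor\frac1{8\epsilon}\right\rfloor,\qquad\delta\coloneqq\frac2\ell\in[8\epsilon,16\epsilon],\qquad k\coloneqq\left\lceil\frac{8\ln(100n)}{\delta^2}\right\rceil,\qquad\beta\coloneqq2\left\lfloor\frac m{2k}\right\rfloor.
\end{align*}
Take an input for Lemma~\ref{lem:hidden} and pad it to $m$ strings with fixed unmarked strings. Assign the strings to the rows by a uniformly random bijection. Let $A_{ij}$ be the entry of the string of row $i$ at a uniformly random position, chosen independently for each $(i,j)$. A query to $A$ can be simulated with two queries to the input.

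Let $W$ be the set of the $k$ rows with marked strings. Given the bijection, the entries of $A$ are independent signs, with mean $\delta$ in the rows of $W$ and mean $0$ elsewhere. Let $a$ denote a random vector distributed as a column of $A$. For $C$ large enough, each of the following events has probability at least $0.99$.
\begin{enumerate}[label=(\roman*)]
\item Every column has average at least $\delta/2$ over $W$, so the game has value at least $\delta/2$.
\item The average of every row is within $\delta/8$ of its expectation.
\item Every $x\in\Delta_m$ satisfies $\E|\langle x,a\rangle|\leq\frac1n\sum_j|(A^\top x)_j|+\delta/2$.
\end{enumerate}
The first two follow from Hoeffding's inequality and a union bound. The third follows from Fact~\ref{fact:dev}, applied with $\psi(t)=\min\{|t|,1\}$ to the functions $x\mapsto\langle x,a\rangle$ indexed by $a\in\{\pm1\}^m$. These satisfy \eqref{rad} with $\rho=\sqrt{2\ln(2m)}$ by Fact~\ref{fact:massart}.

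With probability at least $1/2$, the three events hold and the algorithm returns an $\epsilon$-equilibrium $(x,y)$. In that case, (i) gives $(A^\top x)_j\geq\delta/2-\epsilon\geq3\delta/8$ for all $j$. Writing $x(W)\coloneqq\sum_{i\in W}x_i$ and using (ii),
\begin{align*}
\frac{3\delta}8\leq\frac1n\sum_{j=1}^n|(A^\top x)_j|=\frac1n\sum_{j=1}^n(A^\top x)_j\leq\delta\,x(W)+\frac\delta8.
\end{align*}
Thus $x(W)\geq1/4$, and (iii) gives $\E|\langle x,a\rangle|\leq2\delta$. We can couple $a$ with a vector $\zeta$ of independent uniform signs so that $\E|a_i-\zeta_i|\leq\delta$ for all $i$. Then $\E|\langle x,\zeta\rangle|\leq3\delta$. The Khintchine inequality $\|x\|_2\leq\sqrt2\,\E|\langle x,\zeta\rangle|$ \citep{szarek76} now yields $\|x\|_2\leq5\delta$.

Let $H\coloneqq\{i\mid x_i\geq1/(8k)\}$, which has at most $8k$ elements. We have $x(W\setminus H)\leq1/8$, and so $x(W\cap H)\geq1/8$. By the Cauchy-Schwarz inequality, $|W\cap H|\geq1/(1600\delta^2)$.

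Given $A$ and $W$, the assignment of the marked strings to the rows of $W$ is uniform and independent of the output of the algorithm. Hence each marked string is assigned to a row of $H$ with probability at least $1/(3200k\delta^2)=\Omega(1/\Lambda)$. We repeat the experiment $r=\mathcal O(\Lambda^2)$ times independently, each time reading in full the strings assigned to $H$. This finds all marked strings with probability at least $2/3$. By Lemma~\ref{lem:hidden},
\begin{align*}
r\,(2q+8k\ell)=\Omega(k\ell\sqrt\beta).
\end{align*}
Since $\beta=\Omega(C\Lambda^4)$, the term $8rk\ell$ is at most half of the right-hand side for $C$ large enough. Using $k\beta\geq m/2$ and $k\geq1/\delta^2$, we conclude that
\begin{align*}
q=\Omega\left(\frac{\ell\sqrt{km}}{\Lambda^2}\right)=\Omega\left(\frac{\sqrt{m+n}}{\epsilon^2\Lambda^2}\right).
\end{align*}
\end{proof}

\section{Final remarks}

Blending constrained steps with scans at a hierarchy of precisions determines, up to logarithmic factors, the quantum query complexity of the Lasso and that of finding equilibria in large zero-sum games. For games, the additive term $1/\epsilon^4$ comes from reading the active subgame. Because of it, our bound improves on the previous ones only when $m+n$ exceeds about $1/\epsilon^3$, and the exact complexity remains open for $m+n<1/\epsilon^4$. Our lower bound concerns finding strategies and does not cover estimating only the value of the game. The logarithmic factors and the additive classical running time are large, and we have made no attempt to optimize them.

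\appendix

\section{Prerequisites for proofs}

The first fact is a case of Massart's lemma \citep[Theorem~3.7]{mrt18}. The second is the adversary bound of \citet{amb02}, stated for a symmetric relation.

\begin{fact}
\label{fact:massart}
If $a_1,\ldots,a_P\in[-1,1]^q$ and $\zeta_1,\ldots,\zeta_P$ are independent uniform signs, then $\E\|\sum_s\zeta_sa_s\|_\infty\leq\sqrt{2P\ln(2q)}$.
\end{fact}

\begin{fact}
\label{fact:adv}
Consider a Boolean function defined on a nonempty set of binary inputs, and a symmetric relation on this set under which related inputs have different values. Suppose that every input has at least $K$ neighbors. Let $l_{u,p}$ be the number of neighbors of $u$ that differ from $u$ at position $p$. Suppose that $l_{u,p}\,l_{u',p}\leq l$ whenever $u$ and $u'$ are related and differ at $p$. Then computing the function with probability at least $2/3$ requires $\Omega(K/\sqrt l)$ quantum queries.
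\end{fact}

The next lemma is a coarse form of the restricted isometry estimates of \citet{rv08} and \citet{hr16}. We include a short proof by Maurey's sampling argument.

\begin{lemma}
\label{lem:sketch}
Let $\mu$ be a distribution on $[-1,1]^d$ and let $\xi,\eta\in(0,1)$. Let $\widehat\mu$ be the empirical distribution of $k$ independent samples from $\mu$, for a suitable $k=\Ot(1/\xi)$. With probability at least $1-\eta$, for all $w$ with $\|w\|_1\leq2$ and for both orderings $(\nu,\nu')$ of $\mu$ and $\widehat\mu$,
\begin{align*}
\tfrac12\,\E_{a\sim\nu}\langle a,w\rangle^2\leq48\cdot\tfrac12\,\E_{a\sim\nu'}\langle a,w\rangle^2+\xi.
\end{align*}
\end{lemma}

\begin{proof}
Let $t_0$ be the largest number of the form $2^{-i}$ with $t_0\leq\sqrt\xi$, and let $\mathcal T\coloneqq\{t_0,2t_0,\ldots,1,2\}$. For $t\in\mathcal T$, set
\begin{align*}
\delta_t\coloneqq\frac\xi{16t^2|\mathcal T|},\qquad s_t\coloneqq\left\lceil\frac{128\ln(4/\delta_t)}{t^2}\right\rceil.
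\end{align*}
Let $\mathcal N_t$ be the set of averages of $s_t$ elements of $\{0,\pm2e_1,\ldots,\pm2e_d\}$, so that $|\mathcal N_t|\leq(2d+1)^{s_t}$.

For $w'\in\mathcal N_t$, let $E\coloneqq\{a\mid|\langle a,w'\rangle|\geq3t/4\}$. By the Chernoff bounds, $\nu(E)\leq2\nu'(E)+\delta_t$ holds for both orderings, except with probability $2e^{-k\delta_t/8}$. Since $s_t/\delta_t=\Ot(1/\xi)$, a sample of size $k=\Ot(1/\xi)$ makes this hold for all $t\in\mathcal T$ and $w'\in\mathcal N_t$ with probability at least $1-\eta$. We work on this event.

Fix $w$ with $\|w\|_1\leq2$ and fix $t\in\mathcal T$. Write $w$ as the mean of a random element of $\{0,\pm2e_1,\ldots,\pm2e_d\}$, and let $w'$ be the average of $s_t$ independent copies. For each $a$, Hoeffding's inequality shows that $|\langle a,w-w'\rangle|>t/4$ with probability at most $2e^{-s_tt^2/128}\leq\delta_t/2$. Hence there is $w'\in\mathcal N_t$ for which the set of such $a$ has $(\mu+\widehat\mu)$-measure at most $\delta_t$. With $E$ defined from this $w'$,
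\begin{align}
\nu(|\langle a,w\rangle|\geq t)\leq\nu(E)+\delta_t\leq2\nu'(E)+2\delta_t\leq2\nu'(|\langle a,w\rangle|\geq t/2)+4\delta_t.\label{tail}
\end{align}
Every $u\in[0,2]$ satisfies
\begin{align*}
u^2\leq t_0^2+4\sum_{t\in\mathcal T}t^2\,\mathbf 1_{\{u\geq t\}}\qquad\text{and}\qquad\sum_{t\in\mathcal T}t^2\,\mathbf 1_{\{u\geq t/2\}}\leq6u^2.
\end{align*}
Applying these with $u=|\langle a,w\rangle|$ and using \eqref{tail}, we obtain
\begin{align*}
\E_\nu\langle a,w\rangle^2\leq t_0^2+48\,\E_{\nu'}\langle a,w\rangle^2+16\sum_{t\in\mathcal T}t^2\delta_t\leq48\,\E_{\nu'}\langle a,w\rangle^2+2\xi.
\end{align*}
\end{proof}

\end{document}
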